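# Positive sectional curvature on $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ admits a Riemannian metric of positive sectional curvature. We perturb a nonnegatively curved metric that has a long neck. This reduces the problem to an inequality for the geodesic flow of a two-sphere. We solve that inequality using small divisors on a nearly round Liouville surface.

## 1. Introduction

Five closed simply connected four-manifolds are known to carry nonnegative sectional curvature:
$$S^4,\qquad \mathbb{CP}^2,\qquad S^2\times S^2,\qquad \mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2,\qquad \mathbb{CP}^2\#\mathbb{CP}^2 .$$
The last two are due to Cheeger [5]. It was long conjectured that $S^4$ and $\mathbb{CP}^2$ are the only closed orientable four-manifolds with positive curvature. Up to homeomorphism, Hsiang and Kleiner [10] proved this for metrics with a nontrivial Killing field. Bär [2] proved it for geometrically formal metrics, and more generally when the lengths of harmonic two-forms satisfy a gradient bound.

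In 2026 Brendle and Hung [4] disproved the conjecture by constructing a positively curved metric on $S^2\times S^2$. Further constructions on the same manifold appear in [6, 8, 12], and metrics on $S^2\times S^3$ and $S^3\times S^3$ appear in [9]. To my knowledge, $S^4$, $\mathbb{CP}^2$ and $S^2\times S^2$ are the only closed orientable four-manifolds previously known to have positive curvature. Cheeger's connected sums were known to satisfy weaker conditions, such as positive biorthogonal curvature [3].

**Theorem.** *The manifold $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ admits a smooth Riemannian metric of positive sectional curvature.*

So a positively curved four-manifold can be a nontrivial connected sum, and its intersection form can be odd and indefinite. Together with [4], the theorem shows that both $S^2$-bundles over $S^2$ have positive curvature. Of the five manifolds above, only $\mathbb{CP}^2\#\mathbb{CP}^2$ remains undecided. The proof uses neither the theorem of [4] nor computer calculation.

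**Outline.** Our manifold is obtained from $[0,\ell]\times S^3$ by collapsing the Hopf circles at both ends. We start from a nonnegatively curved metric with $\ell$ large and shear it, replacing $dr$ by $dr+tX$ for a one-form $X$ on $S^3$.

- Section 3 shows that the ends only restrict which $X$ may be used. Positivity then follows from an inequality on $S^3$.
- Section 4 turns this into a condition on the geodesic flow of the base $S^2$, lifted to $S^3$. Roughly, we need a function $G$ of a prescribed type whose primitive along the flow is larger than $G$ in mean square.
- Section 5 constructs the base metric and $G$. On three closed geodesics we give $G$ frequency $1/2$ by hand. On most invariant tori we give it a Fourier mode of very small frequency.

Minimizing the perturbed curvature over nearby planes is the framework of Brendle and Hung. Letting the flats drift and adding second derivatives along them also appears in Fang–Wu [8] and Li–Petersen [12]. The expression $Q_X$ below is the one that governs positive curvature on circle bundles [7]. For Liouville surfaces see [11]. The new ingredients are the reduction to the neck and the resonance construction.

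## 2. Notation and a curvature formula

Let $B=(S^2,g_B)$ be oriented, with complex structure $J$ and Gauss curvature $K>0$. Let $N\cong S^3$ be the double cover of the unit tangent bundle $UB$, and write $w(x)\in UB$ for the image of $x\in N$. Then $N\to B$ is a principal circle bundle. Its generator $\partial_\theta$ has period $2\pi$ and rotates $w$ clockwise with speed $2$.

Let $\vartheta$ be the Levi-Civita connection form, with $\vartheta(\partial_\theta)=1$. Define one-forms on $N$ by $\sigma=\langle w,\cdot\rangle$ and $\sigma^\perp=\langle Jw,\cdot\rangle$. The structure equations give
$$d\sigma=2\sigma^\perp\wedge\vartheta,\qquad d\vartheta=f\,\sigma\wedge\sigma^\perp,\qquad f=K/2. \tag{1}$$

Vectors in $\ker\vartheta$ are called *horizontal*, and $J$ acts on them. A *horizontal geodesic* is a horizontal lift of a unit speed geodesic of $B$. A prime on a function along such a curve denotes its derivative in arclength $s$. Since $w$ is parallel along horizontal curves, the velocity $T$ of a horizontal geodesic satisfies
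$$\sigma(T)'=\sigma^\perp(T)'=0. \tag{2}$$
Let $H$ be the horizontal lift of $w$. Its flow $\Phi_s$ is the geodesic flow lifted to $N$.

A real one-form $\beta$ on $N$ has *weight one* if, in local trivializations, $\beta=\operatorname{Re}(e^{i\theta}\alpha)$ for a complex one-form $\alpha$ on $B$. The map $\beta\mapsto\beta^*:=\mathcal L_{\partial_\theta}\beta$ is a bijection of the space of such forms.

Let $M$ be obtained from $[0,\ell]\times N$ by collapsing the circle orbits at both ends. It is the double of the disc bundle of Euler number $\pm1$ over $S^2$, so $M\cong\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. We consider metrics
$$g=dr^2+a(r)^2\vartheta^2+g_B .$$
Use the orthonormal frame $e_0=\partial_r$, $e_1=\partial_\theta/a$, $e_2$, $e_3=Je_2$, with $e_2$ horizontal. Put
$$\kappa=-a_{rr}/a,\qquad \nu=af/2,\qquad \nu_i=e_i\nu,\qquad j_i=e_i\log f .$$

**Lemma 1.** *The unnormalized sectional curvature of a decomposable bivector $\sum_{i<k}p_{ik}\,e_i\wedge e_k$ is*
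$$\kappa p_{01}^2-6\nu_0p_{01}p_{23}+\big(K-3\nu^2-|d\log f|^2\big)p_{23}^2+(\nu p_{12}+j_2p_{23})^2+(\nu p_{13}+j_3p_{23})^2 . \tag{3}$$

*Proof.* Let $\omega^i$ be the dual coframe and $\omega^{ik}=\omega^i\wedge\omega^k$. The nonzero connection forms are
$$\omega^1_0=\tfrac{a_r}{a}\omega^1,\qquad \omega^1_2=\nu\omega^3,\qquad \omega^1_3=-\nu\omega^2,\qquad \omega^2_3=\bar\omega^2_3-\nu\omega^1,$$
where $\bar\omega^2_3$ is the connection form of $B$. Hence
$$\begin{aligned}
\Omega^0_1&=\kappa\omega^{01}-2\nu_0\omega^{23},\qquad \Omega^0_2=-\nu_0\omega^{13},\qquad \Omega^0_3=\nu_0\omega^{12},\\
\Omega^1_2&=\nu_0\omega^{03}+\nu^2\omega^{12}+\nu_2\omega^{23},\qquad \Omega^1_3=-\nu_0\omega^{02}+\nu^2\omega^{13}+\nu_3\omega^{23},\\
\Omega^2_3&=-2\nu_0\omega^{01}+\nu_2\omega^{12}+\nu_3\omega^{13}+(K-3\nu^2)\omega^{23}.
\end{aligned}$$
Now use the Plücker relation $p_{01}p_{23}-p_{02}p_{13}+p_{03}p_{12}=0$ and the identities $\nu_i=\nu j_i$ for $i=2,3$. ∎

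## 3. Reduction to the neck

Fix $\varepsilon>0$ and assume that
$$K>|d\log f|^2+3\varepsilon^2f^2 . \tag{4}$$
Give $N$ the metric $g_N=\varepsilon^2\vartheta^2+g_B$. It has positive sectional curvature, by (3) with $a\equiv\varepsilon$. For a one-form $X$ on $N$ and a horizontal unit vector $T$, define
$$Q_X(T)=\min_{U\perp T}\Big\{|i_TdX|^2+2(\nabla_TdX)(T,U)+R^N(U,T,T,U)\Big\}.$$

**Proposition 2.** *Assume (4). Let $X=\beta+y\vartheta+\Lambda\sigma$, where $\beta$ has weight one, $y\in C^\infty(N)$ and $\Lambda\in\mathbb R$. Suppose that some $\psi\in C^\infty(N)$ satisfies*
$$Q_X(T)+\nabla^2\psi(T,T)>0\qquad\text{for all horizontal unit vectors }T. \tag{5}$$
*Then $M$ admits a metric of positive sectional curvature.*

*Proof.* **Step 1: the background metric.** For $\rho\in[\frac12,1]$ let $a$ solve
$$a_{rr}=-\kappa a,\qquad \kappa=\varepsilon^{-2}\big(1+\rho-2\rho a^2/\varepsilon^2\big),\qquad a(0)=0,\quad a_r(0)=1 .$$
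This is a rescaled Jacobi sine function, and $a_r^2=(1-a^2/\varepsilon^2)(1-\rho a^2/\varepsilon^2)$.

For $\rho<1$ let $\ell$ be its first positive zero. Then $a$ is odd about $0$ and $\ell$, even about $\ell/2$, and increases from $0$ to $\varepsilon$ on $[0,\ell/2]$. So $g$ is a smooth metric on $M$. As $\rho\to1$ we have $\ell\to\infty$, and $a\to\varepsilon\tanh(r/\varepsilon)$ smoothly on bounded intervals. Since $\varepsilon^2\kappa\ge1-\rho a^2/\varepsilon^2>0$,
$$|a_r|\le\min(1,\varepsilon^2\kappa),\qquad |a-\varepsilon|\le\varepsilon^3\kappa,\qquad |a_{rr}|\le\varepsilon\kappa . \tag{6}$$

In particular $3\nu^2+9\nu_0^2/\kappa\le3\varepsilon^2f^2$. Completing the square in $p_{01}$ in (3) and using (4), we get
$$\sec_g\ \ge\ c_1\big(p_{01}^2+p_{23}^2+a^2p_{12}^2+a^2p_{13}^2\big)$$
for some $c_1>0$. So $\sec_g\ge0$. Its zero set $Z$ is the closure of the set of planes $\partial_r\wedge T$ with $T$ horizontal.

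The functions $p_{01},p_{23}$ cut out transversally the manifold of mixed planes $V\wedge T$. Here $V$ is a unit vector tangent to a fibre of the $S^2$-bundle $M\to B$. The function $a(p_{12}^2+p_{13}^2)^{1/2}$ is the length of the horizontal part of the contraction of the bivector with $\partial_\theta$. It is therefore Lipschitz, and on mixed planes it equals $|\langle V,\partial_\theta\rangle|$. Zero is a regular value of $\langle V,\partial_\theta\rangle$ on the unit tangent bundle of a fibre. This includes the poles, where $\nabla\partial_\theta$ is invertible. Consequently
$$\sec_g\ge c_2\operatorname{dist}(\cdot,Z)^2 . \tag{7}$$
On a region $\{r\le R\}$ with $R$ fixed, $c_2>0$ can be chosen independently of $\rho$ near $1$, because the argument also applies at $\rho=1$.

**Step 2: the perturbation.** Fix a smooth cutoff $\chi(r)$ that vanishes near $0$ and equals $1$ for $r\ge1$. Put $\zeta=r(1-\chi)$. Extend these functions from $[0,\ell/2]$ to $[0,\ell]$ so that $\chi$ is even and $\zeta$ is odd about $\ell/2$. Using symmetric products, set
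$$h=2\,dr\,\big(\beta+\chi(y\vartheta+\Lambda\sigma)\big)+2\zeta\,\vartheta\,\beta^* .$$

This tensor is smooth on $M$. To see this near $r=0$, write $\vartheta=d\theta+A$, $\beta=\operatorname{Re}(e^{i\theta}\alpha)$ and $z=re^{i\theta}$. Then
$$h=2\operatorname{Re}\big((dz+izA)\,\alpha\big).$$
The reflection $r\mapsto\ell-r$ sends $h$ to $-h$, which handles the other end.

For a symmetric two-tensor $k$, let $Lk$ denote the derivative of $\sec_{g+tk}$ at $t=0$. If $x(s)$ is a horizontal geodesic, the strip $(r,x(s))$ is flat and totally geodesic. The Gauss equation therefore gives
$$Lk(\partial_r\wedge T)=\partial_r\partial_s\,k(\partial_r,T)-\tfrac12\partial_r^2\,k(T,T)-\tfrac12\partial_s^2\,k(\partial_r,\partial_r). \tag{8}$$
We have $h(T,T)=h(\partial_r,\partial_r)=0$ and $h(\partial_r,T)=\beta(T)+\chi\Lambda\sigma(T)$. The first summand is independent of $r$, and by (2) the second is independent of $s$. So $Lh=0$ on $Z$.

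For $\Pi_0\in Z$ define
$$\mathcal Q_k(\Pi_0)=\liminf_{t\to0,\ \Pi\to\Pi_0}t^{-2}\sec_{g+th+t^2k}(\Pi).$$
Taylor expansion in $t$ gives $\mathcal Q_{k+k_1}=\mathcal Q_k+Lk_1$. If $\mathcal Q_k>0$ on $Z$, then $g+th+t^2k$ has positive curvature for small $t\ne0$. Indeed, otherwise a sequence of nonpositively curved planes, with $t\to0$, would accumulate at a point of $Z$.

We start with $k_0=\chi X^2$. By (7) and the bound $|Lh|\le C\operatorname{dist}(\cdot,Z)$, for each fixed $R$ there is a constant $C_R$, independent of $\rho$ near $1$, such that
$$\mathcal Q_{k_0}\ge-C_R\qquad\text{where }\min(r,\ell-r)\le R. \tag{9}$$

**Step 3: the neck.** We claim that there are $\kappa_0,C>0$, independent of $\rho$, such that
$$\mathcal Q_{k_0}(\partial_r\wedge T)\ge\tfrac14Q_X(T)-C\kappa\qquad\text{where }1<r<\ell-1\text{ and }\kappa\le\kappa_0 . \tag{10}$$

In this region the perturbed metric is $(dr+tX)^2+a^2\vartheta^2+g_B$. For $V\in TN$ write $\tilde V=V-tX(V)\partial_r$. Every plane near $Z$ is spanned by vectors
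$$\partial_r+\tilde U,\qquad \tilde T+\gamma\tilde e_1,$$
where $T$ is a horizontal unit vector, $U\in TN$ is small and orthogonal to $T$, and $\gamma$ is small.

Let $F(t,U,\gamma)$ be the unnormalized curvature of this pair. For every $r$ and $T$, both $F$ and its differential vanish at the origin, because $\sec_g\ge0$ and $Lh|_Z=0$. Let $F_2$ be its quadratic part. The coefficients of $F_2$ are smooth functions of $T$ and $(a,a_r,a_{rr})$. By (3), the coefficient of $\gamma^2$ is $\kappa$.

At $(a,a_r,a_{rr})=(\varepsilon,0,0)$ we have a connection metric over $(N,g_N)$. With $S=T+\gamma e_1$, O'Neill's formulas give
$$F=\tfrac{t^2}4|i_SdX|^2-t(\nabla_SdX)(S,U)+R^N(U,S,S,U)-\tfrac34t^2\,dX(U,S)^2 .$$
The quadratic part of this expression does not involve $\gamma$. It equals
$$F_2^0=\tfrac{t^2}4Q_X(T)+R^N(U-tU_0,T,T,U-tU_0)$$
for a bounded vector $U_0=U_0(T)\perp T$.

By (6), the coefficients of $F_2$ and $F_2^0$ differ by $O(\kappa)$. Hence
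$$\begin{aligned}
F_2&\ge F_2^0+\kappa\gamma^2-C_1\kappa\,(|t|+|U|)(|t|+|U|+|\gamma|)\\
&\ge F_2^0+\tfrac\kappa2\gamma^2-C_2\kappa\,(t^2+|U|^2).
\end{aligned}$$
Since $N$ has positive curvature, for small $\kappa$ this yields
$$F_2\ge\big(\tfrac14Q_X(T)-C\kappa\big)t^2+\tfrac\kappa2\big(t^2+|U|^2+\gamma^2\big).$$
Near any given point of $Z$, the last term absorbs the cubic remainder $F-F_2$. The area of the spanning pair tends to $1$. This proves (10).

**Step 4: compensating at the ends.** By (5) there is $c_3>0$ with $\frac14(Q_X+\nabla^2\psi)\ge3c_3$ on horizontal unit vectors. The function $\kappa$ decreases on $[0,\ell/2]$ and converges to $2\varepsilon^{-2}\operatorname{sech}^2(r/\varepsilon)$ as $\rho\to1$. So we can fix $R>1$ such that $\kappa\le\min(\kappa_0,c_3/C)$ on $[R,\ell-R]$ for all $\rho$ near $1$.

Put $k_1=k_0-\frac12\chi\psi\,dr^2$. By (8), (9) and (10),
$$\mathcal Q_{k_1}\ge2c_3\ \text{ on }[R,\ell-R],\qquad \mathcal Q_{k_1}\ge-C_3\ \text{ elsewhere},$$
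where $C_3>0$ is independent of $\rho$.

Choose a smooth function $\chi_R:[0,\ell]\to[0,1]$ that equals $1$ within distance $R$ of the ends and vanishes beyond distance $R+1$. Its mean $\bar\chi_R$ is at most $2(R+1)/\ell$. Solve
$$\phi_{rr}=(C_3+2c_3)(\chi_R-\bar\chi_R),\qquad \phi_r(0)=\phi_r(\ell)=0 .$$
Near each end, $\phi$ is an even quadratic polynomial in the distance to that end. So $k=k_1-2\phi\,g_B$ is smooth on $M$. By (8),
$$\mathcal Q_k=\mathcal Q_{k_1}+\phi_{rr}\ge2c_3-(C_3+2c_3)\bar\chi_R\qquad\text{on }Z .$$
This is positive once $\rho$ is close enough to $1$. ∎

The form $\beta$ is essential. If $\beta=0$, the two ends remain disjoint totally geodesic surfaces, which Frankel's theorem forbids in positive curvature.

## 4. Reduction to the geodesic flow

For a function on $N$, a prime now denotes the derivative along $H$. For a weight-one form $\beta$ and a function $\xi\in C^\infty(N)$, define
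$$b=\frac{d\beta(H,JH)}{f},\qquad G=\beta^*(H)+b',\qquad \mathcal J(\beta,\xi)=2G\xi'-(\xi'')^2-2G^2 .$$
All measures below are Borel probability measures.

**Proposition 3.** *There is an absolute constant $\delta_0>0$ with the following property. Suppose that $|K-1|+|dK|<\delta_0$ on $B$. Suppose also that there are a weight-one form $\beta$ and finitely many functions $\xi_i\in C^\infty(N)$ with*
$$\max_i\int\mathcal J(\beta,\xi_i)\,dm\ge\tfrac14\qquad\text{for every ergodic $\Phi$-invariant measure }m. \tag{11}$$
*Then the hypotheses of Proposition 2 hold for suitable $\varepsilon,y,\Lambda,\psi$.*

*Proof.* **Step 1: a formula for $Q_X$.** For small $\delta_0$ and $\varepsilon$, condition (4) holds. Along a horizontal geodesic in $N$ take $e_2=T$. Put
$$\nu=\varepsilon f/2,\qquad j=f'/f,\qquad D=K-3\nu^2-j^2,$$
$$u=dX(T,e_1),\qquad v=dX(T,e_3),\qquad \mathcal E=u'/\nu-v .$$
We have $\nabla_Te_1=\nu e_3$ and $\nabla_Te_3=-\nu e_1$. For $U=U_1e_1+U_3e_3$, this and (3) give
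$$\begin{aligned}
(\nabla_TdX)(T,U)&=\mathcal E\,(\nu U_1-jU_3)+(v'+\nu u+j\mathcal E)\,U_3,\\
R^N(U,T,T,U)&=(\nu U_1-jU_3)^2+DU_3^2 .
\end{aligned}$$
Minimizing over $U$,
$$Q_X=u^2+v^2-\mathcal E^2-\frac{(v'+\nu u+j\mathcal E)^2}{D}.$$
We may assume $5\nu^2/D\le\frac12$. The inequality $(A+\nu u)^2\le\frac54A^2+5\nu^2u^2$ then gives
$$Q_X\ge\tfrac12u^2+P,\qquad P:=v^2-\mathcal E^2-\frac5{4D}(v'+j\mathcal E)^2 . \tag{12}$$
The function $P$ is even in $T$.

**Step 2: it suffices to treat $T=H$.** By (1), the term $\Lambda\sigma$ contributes $2\Lambda\sigma^\perp(T)/\varepsilon$ to $u$ and nothing to $v$. By (2) it contributes nothing to $u'$. So $P$ is independent of $\Lambda$.

Suppose we have found $y$ and $\psi$ with
$$P(H)+\psi''>0\quad\text{on }N. \tag{13}$$
Then $P(T)+\nabla^2\psi(T,T)>0$ on a neighbourhood of $\{T=\pm H\}=\{\sigma^\perp(T)=0\}$. Outside this neighbourhood, $u^2\to\infty$ uniformly as $\Lambda\to\infty$. So (12) implies (5) for large $\Lambda$.

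**Step 3: the choice of $y$.** Write $y=z-b$ with $z$ a real function, and put $W=\frac12\varepsilon^2f^2$. For $T=H$,
$$u=\frac{z'-G}{\varepsilon},\qquad v=fz,\qquad \mathcal E=\frac2{\varepsilon^2f}\big(z''-Wz-G'\big).$$
The equation
$$z''-Wz=G' \tag{14}$$
has a solution with $z,z',z''$ continuous on $N$. To see this, let $\mu^2=\max W$ with $\mu>0$. The operator
$$(\mu^2-H^2)^{-1}F=\frac1{2\mu}\int_{\mathbb R}e^{-\mu|s|}F\circ\Phi_s\,ds$$
has norm $\mu^{-2}$ on $C(N)$. Since $0\le\mu^2-W<\mu^2$, a Neumann series solves (14).

For this solution $\mathcal E=0$, and
$$P(H)=f^2\Big(z^2-\frac5{4D}(z'+jz)^2\Big)\ge\frac15\big(z^2-2(z')^2\big). \tag{15}$$
The inequality holds whenever $\delta_0$ and $\varepsilon$ are below an absolute constant. Indeed, at $K\equiv1$ and $\varepsilon=0$ the difference of the two sides is the positive definite form $\frac1{20}z^2+\frac7{80}(z')^2$. This fixes $\delta_0$.

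Let $m$ be an invariant measure, so that we may integrate by parts along $H$. Multiplying (14) by $z$ gives $\int\big((z')^2+Wz^2\big)dm=\int Gz'\,dm$. Hence
$$\int(z')^2dm\le\int G^2dm .$$
Multiplying (14) by $\xi_i$ gives $\int z(\xi_i''-W\xi_i)\,dm=-\int G\xi_i'\,dm$. Expanding $\int(z+\xi_i''-W\xi_i)^2dm\ge0$, we obtain
$$\int z^2dm\ge\int\big(2G\xi_i'-(\xi_i''-W\xi_i)^2\big)dm .$$
Together with (15), these inequalities show that
$$\int P(H)\,dm\ge\frac15\max_i\int\mathcal J(\beta,\xi_i)\,dm-O(\varepsilon^2),$$
uniformly in $m$.

Fix $\varepsilon$ small. By (11) and the ergodic decomposition, $\int P(H)\,dm\ge\frac1{40}$ for every invariant $m$.

We can approximate $z$ by a smooth function so that $z,z',z''$ all change uniformly little. First mollify along the flow, and then replace $z$ inside the mollifying integral by a uniformly close smooth function. Since $P(H)$ is a polynomial in $z,z',z''$ with continuous coefficients, we obtain a smooth $y$ with $\int P(H)\,dm>0$ for all invariant $m$.

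**Step 4: the choice of $\psi$.** For large $S$, the average
$$P_S=\int_{-S}^S\frac{S-|s|}{S^2}\,P(H)\circ\Phi_s\,ds$$
is positive everywhere. Otherwise a weak limit of these orbit averages would be an invariant measure with $\int P(H)\,dm\le0$. The smooth function
$$\psi=\int_{-S}^S\frac{(S-|s|)^3}{6S^2}\,P(H)\circ\Phi_s\,ds$$
satisfies $\psi''=P_S-P(H)$. This proves (13). ∎

## 5. Construction of the base metric

**Proposition 4.** *There are metrics $g_B$, arbitrarily $C^\infty$-close to the unit round metric, for which (11) holds with suitable $\beta$ and $\xi_i$.*

We identify the unit tangent bundle of any metric with the round one, using the positive square root of the endomorphism relating the two metrics. This identification is circle equivariant and depends smoothly on the metric. Thus $N$ and the space of weight-one forms are fixed, while $H$, $G$ and $\mathcal J$ vary smoothly with the metric.

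### 5.1. Three great circles

Start with the round sphere $S^2\subset\mathbb R^3$. Every orbit of $H$ has period $4\pi$ and covers a great circle twice. The map $\Phi_{2\pi}$ is the action of $-1\in S^1$. The orbits are parametrized by the unit normals $n\in S^2$ of oriented great circles. Write $\bar{\mathcal J}(n)$ for the orbit average of $\mathcal J$.

**Lemma 5.** *There are $\beta_0$ and $\xi_0$ for which $\bar{\mathcal J}>\frac12$ at the six points $(\pm1,0,0)$, $(0,\pm1,0)$, $(0,0,\pm1)$.*

*Proof.* Let $x(s)$ be an orbit over one of the three coordinate great circles. The orbit over the reversed circle is $s\mapsto e^{i\pi/2}x(-s)$.

Over a tubular neighbourhood of the circle, define a complex function $\mathsf e$ on $N$ by three conditions:

- $\mathsf e(x(s))=e^{is/2}$;
- $\mathsf e(e^{i\theta}x)=e^{i\theta}\mathsf e(x)$;
- $\mathsf e$ is constant along horizontal lifts of geodesics normal to the circle.

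These conditions are consistent because $x(s+2\pi)=-x(s)$.

Choose a $2\pi$-periodic cutoff $\chi_1(s)$ that vanishes near the crossings with the other two circles. In Fermi coordinates put $\beta_0^*=\operatorname{Re}(\chi_1\mathsf e\,ds)$ near the circle. Cut this form off in the normal direction so that its support misses the other two circles.

Over the circle, $d(\chi_1\mathsf e\,ds)$ vanishes on horizontal planes, so $b=0$ there. On the two orbits we therefore have
$$G=\chi_1(s)\cos(s/2)\qquad\text{and}\qquad G=-\chi_1(-s)\sin(s/2),$$
respectively. Add the forms obtained from the three circles.

The six orbits are disjoint. So we can choose a smooth $\xi_0$ with $\xi_0'=4\cos(s/2)$, respectively $\xi_0'=-4\sin(s/2)$, along them. As $\chi_1\to1$ in $L^2$, each of the six averages of $\mathcal J$ tends to $4-2-1=1$. ∎

Put $c(n)=n_3^2-n_1^2$, and let $Y=n\times\nabla c$ be its Hamiltonian vector field on $S^2$. The level $\{c=0\}$ consists of two great circles, and every $Y$-orbit in it converges to one of the points $(0,\pm1,0)$. So every $Y$-invariant measure on $\{c=0\}$ is carried by these two points. The levels $c=\pm1$ consist of the other four points of Lemma 5.

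By weak compactness we can fix $\delta\in(0,\frac14)$ such that
$$\begin{gathered}
\bar{\mathcal J}>\tfrac12\ \text{ on }\{|c|\ge1-\delta\},\\
\int\bar{\mathcal J}\,dm>\tfrac12\ \text{ for every $Y$-invariant measure $m$ on }\{|c|\le\delta\}.
\end{gathered} \tag{16}$$

### 5.2. Liouville metrics with constant rotation number

We use sphero-conical coordinates $\phi_\pm\in\mathbb R/2\pi\mathbb Z$. With $\lambda_\pm=\sin^2\phi_\pm$, they are given by
$$x_1=\cos\phi_-\sqrt{\tfrac{1+\lambda_+}2},\qquad x_2=\sin\phi_+\sin\phi_-,\qquad x_3=\cos\phi_+\sqrt{\tfrac{1+\lambda_-}2}.$$
They identify $S^2$ with the quotient of the torus by $(\phi_+,\phi_-)\mapsto(-\phi_+,-\phi_-)$. There are four branch points, where $\lambda_+=\lambda_-=0$.

Let $E_\pm$ be smooth positive functions on $[0,1]$ that equal $1$ near $0$. Put
$$g_B=(\lambda_++\lambda_-)\left(\frac{E_+(\lambda_+)^2}{1+\lambda_+}\,d\phi_+^2+\frac{E_-(\lambda_-)^2}{1+\lambda_-}\,d\phi_-^2\right). \tag{17}$$
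For $E_\pm\equiv1$ this is the round metric. In general it agrees with the round metric near the branch points, so it is smooth on $S^2$.

The geodesic equations separate. On unit covectors, with momenta $p_\pm$, there is a first integral $c\in[-1,1]$ determined by
$$\frac{1+\lambda_\pm}{E_\pm^2}\,p_\pm^2=\lambda_\pm\mp c .$$
In the time $d\tau=ds/(\lambda_++\lambda_-)$, the motion satisfies
$$\frac{E_\pm^2}{1+\lambda_\pm}\Big(\frac{d\phi_\pm}{d\tau}\Big)^2=\lambda_\pm\mp c . \tag{18}$$

For the round metric, this integral is the function $c(n)$ of §5.1. Indeed, the quadratic form $\operatorname{diag}(-1,0,1)$ restricted to $T_xS^2$ has eigenvalues $\lambda_+,-\lambda_-$, with eigenvectors $\partial_{\phi_+},\partial_{\phi_-}$. So for a velocity at angle $\alpha$ to $\partial_{\phi_+}$, both functions equal $\lambda_+\sin^2\alpha-\lambda_-\cos^2\alpha$. In particular, for every metric (17), $c$ is smooth over the branch points too.

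For $0<c<1$, the level set in $UB$ consists of two regular tori lying over the annulus $0<\phi_+<\pi$. On each, $\phi_+$ oscillates and $\phi_-$ circulates monotonically. By (18), the respective $\tau$-periods are
$$\tau_+=2\int_c^1\frac{E_+(\lambda)\,d\lambda}{\sqrt{\lambda(1-\lambda^2)(\lambda-c)}},\qquad \tau_-=2\int_0^1\frac{E_-(\mu)\,d\mu}{\sqrt{\mu(1-\mu^2)(\mu+c)}} .$$
For $-1<c<0$ the two variables exchange roles.

We now make the ratio of the periods constant on each of the ranges $c\ge\delta$ and $c\le-\delta$. For $\lambda>0$ define
$$\mathcal KE(\lambda)=\frac{\sqrt{\lambda(1+\lambda)}}\pi\int_0^1\frac{E(\mu)\,d\mu}{(\lambda+\mu)\sqrt{\mu(1-\mu)}} .$$
We use the elementary integral
$$\int_c^1\frac{d\lambda}{(\lambda+\mu)\sqrt{(1-\lambda)(\lambda-c)}}=\frac\pi{\sqrt{(1+\mu)(c+\mu)}} .$$
At $c=0$ it shows that $\mathcal K1=1$. For $0<c<1$, together with Fubini's theorem, it gives
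$$\tau_-=2\int_c^1\frac{\mathcal KE_-(\lambda)\,d\lambda}{\sqrt{\lambda(1-\lambda^2)(\lambda-c)}} . \tag{19}$$

Fix a smooth function $\chi_2:[0,1]\to[0,1]$ that vanishes on $[0,\delta/2]$ and equals $1$ on $[\delta,1]$. For small $\eta$, put $E_\pm=1+\chi_2F_\pm$, where $F_\pm$ solve
$$(1\mp\eta)F_\pm=\pm\eta+\mathcal K(\chi_2F_\mp)\qquad\text{on }[\delta/2,1]. \tag{20}$$
The operator $F\mapsto\mathcal K(\chi_2F)$ on $C[\delta/2,1]$ is positive and smoothing, and its norm is $\max\mathcal K\chi_2<1$. So (20) has a unique solution, which is jointly smooth in $(\eta,\lambda)$.

To first order, $F_\pm=\pm\eta F+O(\eta^2)$, where $F$ is the fixed point of the contraction $F\mapsto1-\mathcal K(\chi_2F)$. This contraction preserves the set $\{0\le F\le1\}$, so $F\ge1-\mathcal K\chi_2>0$. With $e=\chi_2F$ we have
$$E_\pm=1\pm\eta e+O(\eta^2),\qquad e\ge0,\qquad e>0\text{ on }[\delta,1],\qquad e=0\text{ on }[0,\delta/2]. \tag{21}$$

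Let $g_\eta$ be the resulting metric (17). It converges smoothly to the round metric as $\eta\to0$. On $[\delta,1]$, equation (20) says that $\mathcal KE_\mp=(1\mp\eta)E_\pm$. By (19) and its counterpart for $c<0$,
$$\frac{\text{circulation period}}{\text{oscillation period}}=\begin{cases}1-\eta,&\delta\le c<1,\\ 1+\eta,&-1<c\le-\delta.\end{cases} \tag{22}$$

### 5.3. Measures near the critical levels

**Lemma 6.** *For all sufficiently small $\eta\neq0$, every invariant measure $m$ of the flow of $g_\eta$ that is supported in $\{|c|\le\delta\}$ or in $\{|c|\ge1-\delta\}$ satisfies $\int\mathcal J(\beta_0,\xi_0)\,dm>\frac12$.*

*Proof.* Suppose not. Then along a sequence $\eta\to0$, with $\eta\ne0$, offending measures $m_\eta$ converge weakly to a measure $m$. This measure is invariant under the round flow, is supported in one of the two sets, and satisfies $\int\bar{\mathcal J}\,d(n_*m)\le\frac12$. By (16) it must be supported in $\{|c|\le\delta\}$. We show by first-order averaging that $n_*m$ is $Y$-invariant, which contradicts (16).

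Push the measures forward to $T^*S^2\setminus0$. Expand the Hamiltonian as $\frac12|p|^2_{g_\eta}=\mathcal H_0+\eta\mathcal H_1+O(\eta^2)$. Any smooth function $\varphi(n)$ Poisson commutes with $\mathcal H_0$. So invariance of $m_\eta$ gives
$$0=\eta\int\{\mathcal H_1,\varphi\}\,dm_\eta+O(\eta^2).$$
Hence $\int\{\mathcal H_1,\varphi\}\,dm=0$.

The Hamiltonian flow of the round norm $|p|$ is $2\pi$-periodic and preserves both $\varphi$ and $m$. We may therefore replace $\mathcal H_1$ by its average $\bar{\mathcal H}_1$ under this flow.

By (21), on round unit covectors,
$$(\lambda_++\lambda_-)\mathcal H_1=-e(\lambda_+)(\lambda_+-c)+e(\lambda_-)(\lambda_-+c).$$
A great circle with $0<|c|<1$ consists of one circulation and one oscillation. Using (18), and continuity at $c=0$, we find
$$\bar{\mathcal H}_1=|p|^2\,\Theta(c),\qquad \Theta(c)=\frac{A(-c)-A(c)}{\pi},\qquad A(c)=\int_{\max(c,0)}^1e(\lambda)\sqrt{\frac{\lambda-c}{\lambda(1-\lambda^2)}}\,d\lambda .$$

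The function $A$ is smooth on $(-1,1)$. For $c<\delta/2$ this holds because $e$ vanishes on $[0,\delta/2]$. For $c>0$ it follows from the substitution $\lambda=c+(1-c)t$. Differentiating under the integral and using (21) gives $dA/dc<0$. Thus $\Theta_c:=d\Theta/dc>0$.

The angular momenta satisfy the $\mathfrak{so}(3)$ relations, so $\{c,\varphi\}$ equals $Y\varphi$ on unit covectors, up to a fixed sign. We conclude that $\int\Theta_c\,Y\varphi\,dm=0$ for every $\varphi$. Since $Yc=0$, we may replace $\varphi$ by $\varphi/\Theta_c$ near $\{|c|\le\delta\}$. This gives $\int Y\varphi\,dm=0$ for every $\varphi$, as required. ∎

It follows that there are $\eta_1>0$ and a $C^2$-neighbourhood $\mathcal U$ of $\beta_0$ such that
$$\int\mathcal J(\beta,\xi_0)\,dm\ge\tfrac14 \tag{23}$$
whenever $0<\eta<\eta_1$, $\beta\in\mathcal U$, and $m$ is as in Lemma 6.

### 5.4. Resonance on the remaining tori

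The set $\{\delta\le|c|\le1-\delta\}\subset UB$ consists of four compact one-parameter families of regular tori. We describe the case $c>0$; the other case is symmetric.

On each torus, the $\partial_{\phi_-}$-component of the velocity has a fixed sign. So the velocity can be deformed linearly to the direction $\pm\partial_{\phi_-}$. Consequently, a loop in the torus with $d$ circulations is homotopic in $UB$ to $d$ times the tangent lift of the great circle $\phi_+=\pi/2$. That lift generates $\pi_1(UB)=\mathbb Z/2$. We draw two conclusions:

- The preimage of each torus in $N$ is a single torus, invariant under $-1\in S^1$.
- A loop with an even number of circulations lifts to a closed loop in $N$.

Fix $\eta_0=1/(2q)<\eta_1$, with $q$ a large integer. By (22), all orbits of $g_{\eta_0}$ on these tori are closed. A primitive orbit in $UB$ has $2q$ circulations and $2q\mp1$ oscillations. So its lifts to $N$ close up after one period.

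**Lemma 7.** *There is $\beta\in\mathcal U$ such that, for the metric $g_{\eta_0}$, each of these tori in $N$ contains a closed orbit $\Gamma$ with $\oint_\Gamma G\,ds\ne0$.*

*Proof.* We have $\oint_\Gamma G\,ds=\oint_\Gamma\beta^*$. On a given torus choose two orbits $\Gamma_1,\Gamma_2$ with different projections to $UB$. The corresponding closed geodesics circulate in the same direction, so neither is the reverse of the other. Hence they have only finitely many intersections and self-intersections.

Each geodesic therefore contains a short arc that misses the other geodesic and is covered exactly once by its $\Gamma_i$. Using weight-one forms supported near these arcs, we see that the linear map
$$\beta\longmapsto\Big(\oint_{\Gamma_1}\beta^*,\ \oint_{\Gamma_2}\beta^*\Big)\in\mathbb R^2$$
is onto.

The orbits $\Gamma_i$ can be continued smoothly to nearby tori. By compactness, we can cover the four families by finitely many parameter intervals $I$ and find one finite-dimensional space $\mathcal V$ of weight-one forms on which all these maps are onto. The pairs $(c,\beta)\in I\times(\beta_0+\mathcal V)$ for which both integrals vanish form a submanifold of codimension two. Since $\dim I=1$, its projection to $\beta_0+\mathcal V$ has measure zero. Choose $\beta\in\mathcal U\cap(\beta_0+\mathcal V)$ outside these finitely many null sets. ∎

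*Proof of Proposition 4.* Fix $\beta$ as in Lemma 7. By the Liouville–Arnold theorem [1, §49], each family of tori in $N$ has angle coordinates $\alpha\in(\mathbb R/2\pi\mathbb Z)^2$ in which
$$H=\omega(c,\eta)\cdot\partial_\alpha .$$
These coordinates depend smoothly on $c$ and on $\eta$ near $\eta_0$. By (22), the direction of $\omega(c,\eta)$ is independent of $c$ within a family, and it is irrational when $\eta$ is irrational. Write
$$G=\sum_{k\in\mathbb Z^2}\hat G_k(c,\eta)\,e^{ik\cdot\alpha}.$$

Consider one torus, with parameter $c_0$, at $\eta=\eta_0$. By Lemma 7, the orbit average of $G$ is not identically zero on it. This average is odd under $-1\in S^1$, so it is not constant. Hence there is $k\ne0$ with
$$k\cdot\omega(c_0,\eta_0)=0,\qquad \hat G_k(c_0,\eta_0)\ne0 .$$
Choose a compact neighbourhood $I$ of $c_0$ in the parameter interval on which $|\hat G_k|$ is bounded away from zero, uniformly for $\eta$ near $\eta_0$. Because the direction of $\omega$ is independent of $c$, the frequency $\varpi=k\cdot\omega(c,\eta)$ tends to zero uniformly on $I$ as $\eta\to\eta_0$. Finitely many such intervals cover the four families.

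Now take $\eta\in(0,\eta_1)$ irrational and close to $\eta_0$. Then $\varpi\neq0$, and the only invariant measure $m$ on each torus is Haar measure. For each interval $I$, choose $\xi_I\in C^\infty(N)$ such that, on the tori with $c\in I$,
$$\xi_I=2\operatorname{Re}\frac{\hat G_k\,e^{ik\cdot\alpha}}{i\varpi^3}.$$
On these tori,
$$\int\mathcal J(\beta,\xi_I)\,dm=\frac{2|\hat G_k|^2}{\varpi^2}-2\int G^2dm .$$
The function $G$ stays bounded as $\eta\to\eta_0$. So for $\eta$ close enough to $\eta_0$, the right side is at least $\frac14$ on all of the finitely many intervals.

Every ergodic measure is supported in one connected component of a level set of $c$. If $\delta\le|c|\le1-\delta$, the last estimate applies. Otherwise (23) applies. Thus (11) holds for $g_\eta$, the form $\beta$, and the functions $\xi_0$ and $\xi_I$. Since $q$ may be arbitrarily large, $g_\eta$ may be taken arbitrarily close to the round metric. ∎

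## 6. Proof of the Theorem

By Proposition 4, choose $g_B$ with $|K-1|+|dK|<\delta_0$ for which (11) holds. Proposition 3 then provides $\varepsilon$, $y$, $\psi$ and $\Lambda$, in this order, satisfying (4) and (5). Proposition 2 gives a metric of positive sectional curvature on $M\cong\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, by choosing first the neck length $\ell$ large and then $t\neq0$ small. ∎
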